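\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,fullpage}

\let\epsilon\varepsilon
\let\phi\varphi

\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\E{{\bf E}}
\def\F{{\bf F}}
\def\C{{\mathcal C}}
\def\St{{\mathcal S}}
\def\Er{{\mathcal E}}
\def\dist{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\begin{document}

\title{Finitely observable invariants and process discrimination\\ on finitely generated groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
One realization of a finite-valued stationary ergodic process, indexed by an infinite finitely generated group, is revealed on larger and larger balls. For time series, entropy is essentially the only isomorphism invariant that can be estimated from such data (Ornstein and Weiss), and one cannot decide whether two samples come from the same $B$-process (Ryabko). We solve both problems for every such group. The optimal costs of lossless coding form a countable family of invariants that can be estimated almost surely, and every invariant that can be estimated in probability is a function of them. In particular, Rokhlin entropy has a universal estimator. A class of ergodic processes closed under isomorphism admits a discrimination procedure if and only if all its members are strongly ergodic, and one procedure serves all such classes. Each of the two theorems on time series turns out to hold on a group if and only if the group is amenable. Both are also strengthened for time series.
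\end{abstract}

\section{Introduction}

What can be learned about a stationary ergodic process by watching one of its realizations? For time series, two theorems mark the limits. Ryabko \cite{r08} showed that one cannot tell whether two independent samples have the same distribution, even for $B$-processes, although these can be consistently estimated in $\bar d$-distance \cite{ow90}. Ornstein and Weiss \cite{ow07} showed that a quantity which can be estimated for all aperiodic ergodic processes, and which does not depend on how the process is encoded, is a continuous function of entropy. Both proofs use the geometry of the line to mislead a given procedure on one scale after another. In this work we find out what can be estimated, and what can be discriminated, when the line is replaced by an arbitrary infinite finitely generated group $G$.

To state the problems, let a field $x=(x_g)_{g\in G}$ with finitely many values in $\N=\{0,1,\dots\}$ be observed at time $n$ on the ball of radius $n$ in $G$. A function $J$ from a class $\C$ of processes to a metric space is {\em finitely observable} if there are functions $s_n$ of these observations such that $s_n\to J(\rho)$ in probability for every $\rho\in\C$. It is {\em strongly observable} if the convergence can be made almost sure, and it is an {\em invariant} if it agrees on isomorphic processes. A {\em discrimination procedure} is a sequence of $\{0,1\}$-valued functions $D_n$ of two independent samples observed in this way. As in \cite{r08}, it is {\em asymptotically correct for $\C$} if, for all $\rho_x,\rho_y\in\C$, the expectation $\E_{\rho_x\times\rho_y}D_n$ tends to 0 when $\rho_x=\rho_y$ and to 1 otherwise.

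Our main result is that the only thing one sample reveals about the isomorphism class of a process is how cheaply the process can be stored. Fix a cost per site for the stored field, and minimize it over all lossless encodings. This minimum is strongly observable, and countably many such minima determine every finitely observable invariant. On amenable groups they all reduce to entropy. On every non-amenable group they contain more, and they can even separate two processes of equal entropy that are factors of each other. For discrimination, the exact condition is strong ergodicity. It follows that the impossibility theorem of \cite{r08} and the theorem of \cite{ow07} are valid on precisely the same groups, the amenable ones.

The results also add to the case $G=\Z$. The conclusion of \cite{ow07} holds as soon as $J$ is unchanged by injective sliding block codes; invariance under all measurable isomorphisms is a consequence. Discrimination is impossible already among the processes isomorphic to any one aperiodic ergodic process.

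The closest earlier work, besides \cite{r08,ow07}, is that of Gutman and Hochman \cite{gh}, who extended \cite{ow07} to convergence in probability and to smaller classes of time series. Testing for ergodic time series is surveyed in \cite{r19}. Yao recently showed that independence is not testable \cite{y2}, and that weak testability does not in general imply strong testability \cite{y1}. For topological obstructions to testing see \cite{dp,loh}. We know of no earlier description of finitely observable invariants on a non-amenable group. The entropy theory that we use for such groups is due to Seward \cite{s1,s2}, and our semicontinuity argument extends to general costs a property known for entropy \cite{s2,as}. Other borrowed ideas are credited where they appear.

We now fix the notation. Let $S$ be a finite symmetric generating set of $G$, and let $e$ be the identity. The neighbours of a site $g$ are the sites $sg$, $s\in S$. Put $[k]=\{0,\dots,k-1\}$; other finite alphabets are identified with such sets. The group acts on fields by $(gx)_v=x_{vg}$. Let $\St_k$ be the set of invariant probability measures on $[k]^G$, which is compact in the weak topology, and let $\Er_k$ be the subset of ergodic ones. Thus $\St_k\subset\St_{k+1}$. A {\em process} $\rho$ is an element of some $\St_k$, and $W_\rho$ is its ergodic decomposition. It is {\em free} if $\rho(gx=x)=0$ for all $g\ne e$. A limit of processes always means a limit within one $\St_l$.

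A {\em system} is a standard probability space with a measure-preserving action of $G$. A measurable function $\eta$ from a system to $[l]$ gives a field $\bar\eta(x)=(\eta(gx))_{g\in G}$, whose distribution is called a {\em coding} of the system. If $\bar\eta(x)$ determines $x$ almost surely, then $\eta$ is a {\em generator} and the coding is a {\em copy}. So the copies of a process are the processes isomorphic to it. A {\em $B$-process} is a coding of an i.i.d.\ field with uniform values in $[0,1]$; for $G=\Z$ this is the class considered in \cite{r08}. A function of a field is {\em local} if it depends on finitely many coordinates. For a local $\eta:[k]^G\to[l]$ the map $\bar\eta$ is a {\em sliding block code}. We call it {\em lossless} if it is injective on all of $[k]^G$; by compactness, $x_e$ is then a local function of $\bar\eta(x)$. Any sequence of local functions can serve as an estimator or a discrimination procedure, by repeating each term until the ball is large enough for the next.

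Write $Pf=|S|^{-1}\sum_{s\in S}f\circ s$ and $A_n=n^{-1}\sum_{j<n}P^j$. On any system, with $s$ uniform in $S$,
\begin{equation}\label{eq:energy}
 \E|f(x)-f(sx)|^2=2\langle f-Pf,f\rangle .
\end{equation}
Hence the fixed points of $P$ in $L^2$ are the invariant functions. The ergodic theorem for Markov operators \cite{kre} then gives $A_nf\to\E f$, almost surely and in $L^1$, for every integrable $f$ on an ergodic system. A system with measure $\mu$ is {\em strongly ergodic} if $\mu(I_j)(1-\mu(I_j))\to0$ for every sequence of sets that is {\em asymptotically invariant}, that is, satisfies $\mu(I_j\triangle sI_j)\to0$ for all $s\in S$.

Let $H$ denote Shannon entropy. The (Rokhlin) {\em entropy} $h$ of a non-atomic ergodic system is the infimum of $H$ over its countable generating partitions. Seward's generator theorem \cite{s1} states that every finite probability vector $p$ with $H(p)>h$ is the distribution of a generator. In particular, for a process the infimum can be taken over finite-valued generators.

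\section{Main results}

Let $\mathcal L$ be the countable set of functions $b$ on $\N^G$ that are rational-valued functions of $(\min(y_g,m))_{g\in F}$, for some $m\in\N$ and some finite $F\subset G$. Put $c_b(y)=y_e+b(y)$: the letter $j$ costs $j$, and $b$ is an additional charge on local patterns. The {\em coding costs} of an ergodic process $\rho$ are
$$
 K_b(\rho)=\inf\{\E_\sigma c_b:\ \sigma\text{ is a copy of }\rho\},\qquad K(\rho)=(K_b(\rho))_{b\in\mathcal L}.
$$

\begin{theorem}\label{th:main}
Let $G$ be any infinite finitely generated group.
\begin{itemize}
\item[(i)] Every $K_b$ is a strongly observable invariant on the class of all ergodic processes.
\item[(ii)] Let $J$ be finitely observable on the class of all ergodic processes, or on the class of all free ergodic processes. If $J$ is an invariant, or is merely unchanged by lossless sliding block codes, then $J$ is a function of $K$.
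\item[(iii)] Two ergodic processes have the same $K$ if and only if each is a limit of copies of the other.
\end{itemize}
\end{theorem}

Thus $K$ is a finitely observable invariant that determines all the others. We do not claim that every function of $K$ is observable. Two processes are {\em weakly equivalent} \cite{kec} if each is a limit of codings of the other.

\begin{corollary}\label{cor:ent}
Entropy is strongly observable on the class of non-atomic ergodic processes. Processes with the same $K$ are weakly equivalent, and for non-atomic ergodic processes of zero entropy the converse holds.
\end{corollary}

The next theorem solves the discrimination problem for all classes closed under isomorphism.

\begin{theorem}\label{th:disc}
(i) There is one discrimination procedure that, for every pair of strongly ergodic processes, almost surely errs only finitely often.

(ii) If an ergodic system is not strongly ergodic, then no procedure is asymptotically correct for its binary codings. If the system is a process, then none is asymptotically correct for its copies.

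Consequently, a class of ergodic processes closed under isomorphism has an asymptotically correct discrimination procedure if and only if all its members are strongly ergodic.
\end{theorem}

\begin{corollary}\label{cor:disc}
An asymptotically correct discrimination procedure exists for $B$-processes if and only if $G$ is non-amenable; for mixing processes if and only if $G$ lacks the Haagerup property; and for ergodic processes if and only if $G$ has Kazhdan's property~(T).
\end{corollary}

We can now say on which groups the two theorems about time series remain true.

\begin{theorem}\label{th:amen}
The following are equivalent.
\begin{itemize}
\item[(a)] $G$ is amenable.
\item[(b)] Every finitely observable invariant of free ergodic processes is a function of entropy.
\item[(c)] Every finitely observable function of free ergodic processes that is unchanged by lossless sliding block codes is a continuous function of entropy.
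\item[(d)] No discrimination procedure is asymptotically correct for $B$-processes.
\end{itemize}
\end{theorem}

One might guess from Corollary~\ref{cor:ent} that $K$ amounts to entropy together with the weak equivalence class. It does not. Write $\F_r$ for the free group of rank $r$.

\begin{theorem}\label{th:ex}
On $G=\F_8\times\F_2$ there are two free ergodic processes of equal entropy, each a coding of the other, that are separated by a strongly observable invariant.
\end{theorem}

\medskip
{\em Proof of Theorem~\ref{th:main}:}
Step 1 approximates isomorphisms by invertible sliding block codes. Step 2 extends $K_b$ to an upper semicontinuous affine function on $\St_k$, and Step 3 shows that such functions are strongly observable, which gives (i). Step 4 proves (iii). Step 5 derives (ii) from Baire's theorem.

{\em Step 1.}
Let $\Gamma_l$ be the group of bijective sliding block codes of $[l]^G$. It acts on $\St_l$ by homeomorphisms. We show that
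\begin{equation}\label{eq:rev}
 \text{if $\rho,\sigma\in\St_k$ are isomorphic, then }\sigma\in\overline{\Gamma_{k^2}\rho}.
\end{equation}
The device is Bennett's method of making a computation reversible \cite{ben}. Let $\eta_*$ be a generator of $\rho$ whose coding is $\sigma$, and let $\delta>0$. Choose a local $\psi:[k]^G\to[k]$ with $\rho(\psi(\bar\eta_*(x))\ne x_e)<\delta$. Then choose a local $\eta:[k]^G\to[k]$ so close to $\eta_*$ that
$$
 \rho(\eta\ne\eta_*)<\delta,\qquad \rho(\psi(\bar\eta(x))\ne x_e)<\delta .
$$
Identify the letter $a+ka'\in[k^2]$ with the pair $(a,a')$. With arithmetic modulo $k$, define
$$
 \gamma(x,z)=(y,\ x-\bar\psi(y)),\qquad\text{where } y=z+\bar\eta(x).
$$
From any output one recovers first $x$ and then $z$, so $\gamma\in\Gamma_{k^2}$. The letter of $\gamma(x,0)$ at $e$ equals $(\eta_*(x),0)$ with probability at least $1-2\delta$. Hence $\gamma\rho\to\sigma$ as $\delta\to0$, proving~(\ref{eq:rev}).

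In particular, if $\phi_1,\phi_2,\dots$ are all the lossless sliding block codes defined on $[k]^G$, then
\begin{equation}\label{eq:inf}
 K_b(\omega)=\inf_j\E_\omega\, c_b(\phi_j(x)),\qquad\omega\in\Er_k .
\end{equation}

{\em Step 2.}
Fix $k$ and $b$. By~(\ref{eq:inf}), $K_b$ is bounded and measurable on $\Er_k$. The function
$u(\rho)=\int K_b(\omega)\,dW_\rho(\omega)$
is therefore bounded and affine on $\St_k$. We show that it is upper semicontinuous.

Fix $\rho\in\St_k$ and $\epsilon>0$. Use~(\ref{eq:inf}) to choose, on each ergodic component, the best of the first $m$ codes. For large $m$ this gives an invariant function $\zeta_*:[k]^G\to\{1,\dots,m\}$ with
$$
 \E_\rho\, c_b(\phi_{\zeta_*(x)}(x))<u(\rho)+\epsilon .
$$
Let $[L]$ contain the output alphabets of $\phi_1,\dots,\phi_m$. Let $F\supset S\cup\{e\}$ be a finite set such that $x_e$ can be recovered from $\phi_j(x)|_F$ for each $j\le m$. Take a local $\zeta:[k]^G\to\{1,\dots,m\}$ with $\rho(\zeta\ne\zeta_*)<\delta$, and put
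$$
 \eta(x)=\phi_{\zeta(x)}(x)_e,\qquad R=\{x:\zeta(gx)\ne\zeta(x)\text{ for some }g\in F\}.
$$
Define a local function $\theta$ as follows. Outside $R$ it equals $\eta$. On $R$ it is a letter from $L,\dots,L+Lkm-1$ that records the triple $(\eta(x),x_e,\zeta(x))$. Call a site $g$ marked if $gx\in R$.

The function $\theta$ is a generator for {\em every} $\omega\in\Er_k$. Indeed, $\bar\theta(x)$ shows $\bar\eta(x)$, the marked sites, and the values of $x$ and $\bar\zeta(x)$ at these sites. At an unmarked site $\bar\zeta(x)$ has the same value as at all the neighbours. If $\omega(R)>0$, then marked sites exist almost surely, and $\bar\zeta(x)$ can be read at each site from a nearest marked one. If $\omega(R)=0$, then $\zeta$ is almost surely invariant, hence constant. In both cases $\bar\zeta(x)$ is determined. Finally, for $x\notin R$ the fields $\bar\eta(x)$ and $\phi_{\zeta(x)}(x)$ agree on $F$, which gives $x_e$.

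It follows that $u(\rho')\le\E_{\rho'}c_b(\bar\theta(x))$ for all $\rho'\in\St_k$, and the right side is continuous in $\rho'$. Since $\zeta_*$ is invariant, $\bar\theta(x)$ differs from $\phi_{\zeta_*(x)}(x)$ at any given site with $\rho$-probability at most $|F|\delta$. The alphabet of $\theta$ does not depend on $\delta$. So for small $\delta$ the right side is less than $u(\rho)+\epsilon$ at $\rho'=\rho$. This proves upper semicontinuity.

{\em Step 3.}
We represent $u$ by a decreasing sequence of local functions, using standard separation arguments. Call a local function $f$ on $[k]^G$ a {\em majorant} if $\E_\rho f>u(\rho)$ for all $\rho\in\St_k$.

{\em Step 3a.}
Let $Z\subset\St_k\times\mathbb R$ be a non-empty compact convex set on which $t>u(\rho)$. The Hahn--Banach theorem strictly separates $Z$ from the closed convex set $\{(\rho,t):t\le u(\rho)\}$. The coefficient of $t$ in the separating functional is non-zero, since it separates a point $(\rho,t)\in Z$ from $(\rho,u(\rho))$. Local functions are uniformly dense among the continuous ones, so there is a majorant $f$ with $\E_\rho f<t$ on $Z$.

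Taking $Z$ to be a point, we get $u(\rho)=\inf_n\E_\rho f_n$, where $f_1,f_2,\dots$ are the rational-valued majorants. Now take $Z$ to be the convex hull of the graphs of $\E_\rho f$ and $\E_\rho f'$ for two majorants $f,f'$; this is allowed because $u$ is affine. We get a majorant whose expectation is strictly smaller than both, everywhere on $\St_k$.

{\em Step 3b.}
Let $\mathcal Q$ be the linear span of the functions $f-f\circ s$, with $f$ local and $s\in S$. If $r$ is local and $\E_\rho r>0$ on $\St_k$, then $r+q>0$ everywhere for some $q\in\mathcal Q$. Otherwise $r+\mathcal Q$ could be separated from the open cone of strictly positive continuous functions. The separating functional, once normalized, is a probability measure that is non-positive on $r+\mathcal Q$. It then vanishes on $\mathcal Q$, so it is invariant, and this contradicts the assumption on $r$.

{\em Step 3c.}
Put $v_1=f_1$. Given a majorant $v_n$, take a majorant $f$ whose expectation is smaller than those of $v_n$ and $f_{n+1}$. Take $q\in\mathcal Q$ with $v_n-f+q>0$, and set $v_{n+1}=f-q$. Then $v_{n+1}$ is a majorant and $v_{n+1}\le v_n$ pointwise. By monotone convergence, $v=\lim v_n$ is integrable with $\E_\rho v=u(\rho)$ for every $\rho\in\St_k$.

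The estimator is the local function $A_nv_n$. As in Breiman's argument \cite{bre}, we have
$$
 A_nv\le A_nv_n\le A_nv_m\qquad (n\ge m).
$$
Letting $n\to\infty$ and then $m\to\infty$ gives $A_nv_n\to u(\rho)=K_b(\rho)$ almost surely, for every $\rho\in\Er_k$. When $k$ is not given, use the estimator for the smallest $[k]$ containing all the letters seen so far. Almost surely this is eventually the smallest $k$ with $\rho\in\Er_k$. Statement (i) is proved.

{\em Step 4.}
If an ergodic $\rho$ is a limit of copies of an ergodic $\rho'$, then $K_b(\rho')\le K_b(\rho)$ by Step 2. Since $K_b(\rho)\le\E_\rho c_b$, statement (iii) will follow once we prove, for $\rho\in\Er_k$ and ergodic $\rho'$, that
\begin{equation}\label{eq:lim}
 \text{if $K_b(\rho')\le\E_\rho c_b$ for all $b$, then $\rho$ is a limit in $\St_{4k}$ of copies of $\rho'$.}
\end{equation}

{\em Step 4a.}
Let $B_1,B_2,\dots$ be all the cylinder sets of $\N^G$, each specifying finitely many letters, and put $a=\E_\rho x_e$. Given $j$, the ergodic theorem provides $n$ and rationals $q_i$ such that
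$$
 b=j\sum_{i\le j}|A_n1_{B_i}-q_i|\in\mathcal L
$$
has $\E_\rho b<1/j$. By hypothesis some copy $\sigma_j$ of $\rho'$ satisfies $\E_{\sigma_j}(y_e+b)<a+1/j$. Jensen's inequality gives $j|\sigma_j(B_i)-q_i|\le a+1$ and $j|\rho(B_i)-q_i|\le1$ for $i\le j$. So $\sigma_j\to\rho$ on every cylinder, and hence $\E_{\sigma_j}\min(y_e,k-1)\to a$. Since $\E_{\sigma_j}y_e<a+1/j$, the overflow
$z_g=y_g-\min(y_g,k-1)$
satisfies $\E_{\sigma_j}z_e\to0$.

{\em Step 4b.}
The alphabets of the $\sigma_j$ may grow. We store the overflow in two bits per site, by a greedy matching of the kind used in generator theorems \cite{st,s1}. Suppose $\E z_e<1$. Give each site $v$ one empty slot and $z_v$ tokens, and enumerate $G$ as $g_1,g_2,\dots$. In round $r$, each site $v$ that still has a token places one in the slot of $g_rv$, if this slot is empty. The token is labelled 1 if $v$ has more tokens left, and 0 otherwise.

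Almost surely all tokens are placed. Indeed, if some site keeps a token forever, then it tries every slot, so all slots get filled. By ergodicity, either almost surely some site keeps a token or almost surely none does. By stationarity, the probability that the slot of $e$ is filled equals the expected number of tokens placed by $e$. This is less than 1, which excludes the first case.

Let $\theta_v\in[4]$ consist of two bits: the indicator of $z_v>0$, and the label in the slot of $v$ (0 if the slot stays empty). Then $\Pr(\theta_e\ne0)\le2\E z_e$. The field $\theta$ determines $z$. The first bits show which sites have tokens at the start. If we know, before round $r$, which sites have tokens and which slots are empty, then we know which placements occur in this round, and the labels show which sites have tokens after it.

Thus the field $\min(y_v,k-1)+k\theta_v$ is a copy of $\rho'$ over $[4k]$. It differs from $y$ at $e$ with probability at most $2\E z_e$. These copies converge to $\rho$ as $j\to\infty$, proving~(\ref{eq:lim}).

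{\em Step 5.}
Let $J$ be as in (ii), with estimators $s_n$, and let $\rho\in\Er_l$ belong to its domain. Let $\mathcal M_l$ be $\St_l$ in the first case of (ii), and the set of free elements of $\St_l$ in the second. The latter is a $G_\delta$ set, because $\tau\mapsto\tau(gx=x)$ is upper semicontinuous. So $O=\overline{\Gamma_l\rho}\cap\mathcal M_l$ is a Polish space, on which $\Gamma_l$ acts by homeomorphisms. For $\tau\in\mathcal M_l$, dominated convergence gives
$$
 \Delta(\tau):=\int\min\{1,\dist(J(\omega),J(\rho))\}\,dW_\tau(\omega)=\lim_{n\to\infty}\E_\tau\min\{1,\dist(s_n,J(\rho))\}.
$$
The first expression shows that $\Delta$ is $\Gamma_l$-invariant. The second shows that it is a pointwise limit of continuous functions. By Baire's theorem, for each $\epsilon>0$ its oscillation is less than $\epsilon$ on some non-empty open subset of $O$. This subset contains a point $\gamma\rho$, and its image under $\gamma^{-1}$ is a neighbourhood of $\rho$ with the same oscillation. As $\Delta(\rho)=0$, we obtain
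\begin{equation}\label{eq:cont}
 \Delta(\tau_i)\to0\quad\text{whenever }\tau_i\in O\text{ and }\tau_i\to\rho .
\end{equation}

Now let $\rho,\rho'\in\Er_k$ be in the domain of $J$, with $K(\rho)=K(\rho')$, and take $l=(4k)^2$. By (\ref{eq:lim}) and (\ref{eq:rev}), $\rho'\in\overline{\Gamma_l\rho}$ and $\rho\in\overline{\Gamma_l\rho'}$. So there are $\gamma_i\in\Gamma_l$ with $\gamma_i\rho'\in O$ and $\gamma_i\rho'\to\rho$. By~(\ref{eq:cont}), $\Delta(\rho')=\Delta(\gamma_i\rho')\to0$. Hence $J(\rho')=J(\rho)$, which completes the proof.

\medskip
{\em Proof of Corollary~\ref{cor:ent}:}
The largest entropy of a distribution on $\N$ with mean $a$ is $\Theta(a)=(a+1)\log(a+1)-a\log a$, attained by the geometric distribution. The function $\Theta$ is continuous and strictly increasing, so $h\le\Theta(K_0)$. If $\Theta(a)>h$, then a truncated geometric distribution has mean at most $a$ and entropy greater than $h$, and the generator theorem gives $K_0\le a$. Therefore $h=\Theta(K_0)$, which is strongly observable.

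Equality of the costs implies weak equivalence by Theorem~\ref{th:main}(iii). If $h=0$, there are binary generators $\theta$ with $\Pr(\theta=1)$ arbitrarily small. For any $\eta$ with values in $[l]$, the function $\eta+l\theta$ is a generator. So every coding is a limit of copies, and Theorem~\ref{th:main}(iii) gives the converse.

\medskip
{\em Proof of Theorem~\ref{th:disc}:}
Step 1 constructs the procedure. It uses no speed of convergence of frequencies to probabilities, only the fact that frequencies computed around neighbouring sites are close. Step 2 proves the impossibility.

{\em Step 1.}
With the cylinders $B_i$ as above, put $u_{n,i}=A_{16^n}1_{B_i}$. Define
$$
 D_n(x,y)=1\quad\text{if and only if}\quad|u_{n,i}(x)-u_{n,i}(y)|\ge2^{-n}\text{ for some }i\le n .
$$
If $\rho_x\ne\rho_y$ are ergodic, they differ on some $B_i$, and almost surely $D_n=1$ for all large $n$.

Let $x,y$ be independent samples from one strongly ergodic process, and let $s$ be uniform in $S$. For every $\epsilon>0$ there is an $M$ such that all finite-valued measurable $\xi$ satisfy
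\begin{equation}\label{eq:se}
 \Pr(\xi(x)\ne\xi(y))\le\epsilon+M\Pr(\xi(x)\ne\xi(sx)).
\end{equation}
For binary $\xi$ this holds, even with $\epsilon/2$: counterexamples for $M=1,2,\dots$ would form an asymptotically invariant sequence contradicting strong ergodicity. For general $\xi$, assign independent fair bits to its values and average, which halves both probabilities.

We have $0\le u_{n,i}\le1$ and $|u_{n,i}-Pu_{n,i}|\le16^{-n}$. So~(\ref{eq:energy}) gives $\E|u_{n,i}(x)-u_{n,i}(sx)|\le2\cdot4^{-n}$. Apply~(\ref{eq:se}) to
$$
 \xi=\big(\lfloor2^nu_{n,i}+t\rfloor\big)_{m\le n\le m',\ i\le n}
$$
and average over $t\in[0,1]$. The set of $t$ with $\lfloor a+t\rfloor\ne\lfloor a'+t\rfloor$ has measure at most $|a-a'|$. If $D_n(x,y)=1$ for some $n\in[m,m']$, then $\xi(x)\ne\xi(y)$ for every $t$. Letting $m'\to\infty$, we get
$$
 \Pr(D_n=1\text{ for some }n\ge m)\le\epsilon+M\sum_{n\ge m}2n2^{-n}.
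$$
Let $m\to\infty$ and then $\epsilon\to0$. This proves (i).

{\em Step 2.}
Let an ergodic system with measure $\mu$ have asymptotically invariant sets $I_j$ with $\mu(I_j)\to a\in(0,1)$. It is non-atomic, since an ergodic system with an atom is finite and so strongly ergodic. Every weak limit point of $1_{I_j}$ in $L^2$ is invariant, so $1_{I_j}\to a$ weakly.

For a measurable set $B$, let $\rho_B$ be the coding given by $1_B$. For the statement about the copies of a process over $[k]$, use $x_e+k1_B$ instead; this is a generator for every $B$. Suppose that $D$ is asymptotically correct for all the $\rho_B$. The functions $B\mapsto\E_{\rho_B\times\rho_B}D_n$ are continuous in the complete metric $\mu(B\triangle B')$, and they tend to 0 pointwise. By Baire's theorem there are $N$ and an open ball on which they are at most $a(1-a)$ for all $n\ge N$.

Let $B$ be the centre of the ball, and choose $B'$ in the ball with $\mu(B')\ne\mu(B)$. Then $\rho_B\ne\rho_{B'}$. The sets $U_j=(B'\cap I_j)\cup(B\setminus I_j)$ also lie in the ball. On any finite set of sites, with probability tending to 1, the field coded by $U_j$ equals the one coded by $B'$ if $x\in I_j$ and the one coded by $B$ otherwise. Together with the weak convergence of $1_{I_j}$, this gives
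$$
 \rho_{U_j}\to\tau=a\rho_{B'}+(1-a)\rho_B .
$$
Therefore $\E_{\tau\times\tau}D_n\le a(1-a)$ for all $n\ge N$. But correctness on the four pairs formed from $\rho_B$ and $\rho_{B'}$ gives $\E_{\tau\times\tau}D_n\to2a(1-a)$. This contradiction proves (ii).

\medskip
{\em Proof of Corollary~\ref{cor:disc}:}
Ergodicity, mixing and strong ergodicity pass to codings. It remains to combine Theorem~\ref{th:disc} with three known facts. The i.i.d.\ field is strongly ergodic if and only if $G$ is non-amenable \cite{sch}. A mixing system that is not strongly ergodic exists if and only if $G$ has the Haagerup property \cite[Chapter 2]{ccjjv}. All ergodic systems are strongly ergodic if and only if $G$ has property~(T) \cite{cw,sch}.

\medskip
{\em Proof of Theorem~\ref{th:amen}:}
Corollary~\ref{cor:disc} gives the equivalence of (a) and (d), and (c) clearly implies (b). Steps 1 and 2 show that (a) implies (c). Step 3 proves a rigidity property of fields that satisfy the constraints of an error-correcting code. Step 4 constructs such a field on every non-amenable group, and Step 5 uses it to refute (b).

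{\em Step 1.}
Let $G$ be amenable. Put $\bar h(\rho)=\inf_FH(\rho_F)/|F|$, where $\rho_F$ is the marginal on a finite non-empty $F\subset G$. This is the Kolmogorov--Sinai entropy \cite{dfr}, and it equals $h(\rho)$ for free ergodic $\rho$ \cite{st}. By a copying argument in the manner of \cite{ow87} we show that
\begin{equation}\label{eq:copy}
\begin{array}{c}
 \text{if $\rho'$ is free and ergodic, $\rho\in\Er_k$ and $\bar h(\rho')\le\bar h(\rho)$,}\\
 \text{then $\rho$ is a limit in $\St_{4k}$ of copies of $\rho'$.}
\end{array}
\end{equation}
By~(\ref{eq:lim}) it suffices to prove $K_b(\rho')\le\E_\rho c_b$ for each $b$. To {\em append a bit} to $\rho$ is to pass to the field $x_g+kz_g$, where $z$ is an independent binary i.i.d.\ field. This preserves ergodicity and adds $H(z_e)$ to $\bar h$, and the result tends to $\rho$ as $\Pr(z_e=1)\to0$. So we may assume $\bar h(\rho')<\alpha<\bar h(\rho)$ for some $\alpha$. Let $[l]$ contain both alphabets, and fix $\epsilon>0$.

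{\em Step 1a.}
For a finite $V\subset G$ let $\partial V$ be the set of its sites that have a neighbour outside $V$. Asymptotic notation will refer to $|\partial V|/|V|\to0$, which forces $|V|\to\infty$. Words $w\in[l]^V$ are extended by zeros outside $V$.

Choose a finite $F$ and a convex neighbourhood $U$ of $\rho'_F$ on which $H<\alpha|F|$. Call $w$ {\em typical} if the empirical distribution of the patterns $(gw)|_F$, $g\in V$, lies in $U$. All but $o(|V|)$ sites of $V$ are covered $|F|$ times by the sets $Fg$, $g\in V$. Apply Shearer's inequality \cite{dfr} and then concavity of $H$ to a uniformly chosen typical word $w$. This gives
$$
 \log\#\{\text{typical words}\}\le\frac1{|F|}\sum_{g\in V}H(w|_{Fg})+o(|V|)\le\alpha|V|+o(|V|).
$$
Call $w$ {\em cheap} if $|V|^{-1}\sum_{g\in V}c_b(gw)\le\E_\rho c_b+\epsilon$. By the mean ergodic theorem along F{\o}lner sets, the cheap words have $\rho_V$-probability $1-o(1)$. Hence
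$$
 \bar h(\rho)|V|\le H(\rho_V)\le\log\#\{\text{cheap words}\}+o(|V|).
$$
For every $V$ with $|\partial V|/|V|$ small enough we can therefore fix an injection from typical words to cheap words.

{\em Step 1b.}
The orbit relation of $\rho'$ is, up to a null set, an increasing union of measurable equivalence relations with finite classes \cite{ow80}. Since $\rho'$ is free, each of them gives a partition of $G$ into finite cells that depends equivariantly on the sample. Split the cells into their connected components; the relations still increase to the orbit relation. Choose a root in each cell, measurably and equivariantly.

Let $V_n$ be the cell of $e$ in the $n$th partition. Averaging over $V_n$ is the conditional expectation given the sets invariant under the $n$th relation. Thus $\E(|\partial V_n|/|V_n|)=\Pr(e\in\partial V_n)\to0$. By the reverse martingale theorem and ergodicity, averages of bounded functions over $V_n$ converge to their expectations. So there are $\delta_n\to0$ such that, with probability tending to 1, the cell $V_n$ is {\em good}: it has $|\partial V_n|\le\delta_n|V_n|$ and carries a typical word.

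On each good cell apply the injection of Step 1a, in coordinates in which the root is $e$. Leave the other cells unchanged. Then, at each root and each boundary site of a cell, replace the letter by a new one, not in $[l]$. It records the replaced letter, which neighbours are in the same cell, whether the site is a root, and whether the cell is good. The output determines the cells and their roots, and hence the input. It is thus a copy of $\rho'$, over an alphabet independent of $n$. Averaging over $V_n$ shows that its expected cost is at most $\E_\rho c_b+\epsilon+o(1)$. This proves~(\ref{eq:copy}).

{\em Step 2.}
Let $J$ be as in (c). By~(\ref{eq:copy}) and Theorem~\ref{th:main}, it is a function of $h$. To prove continuity, let $\rho_i$ and $\rho$ be free and ergodic with $h(\rho_i)\to h(\rho)$. If $h(\rho)>0$ we may assume that all of them are i.i.d. Let $\rho\in\Er_k$. For large $i$, append to $\rho$ a bit of entropy $|h(\rho_i)-h(\rho)|$ with $\Pr(z_e=1)\le1/2$, and call the result $\rho_i^+$. Then $\rho_i^+\to\rho$ and $h(\rho_i^+)\ge h(\rho_i)$. By~(\ref{eq:copy}) there are copies $\sigma_i\in\Er_{8k}$ of $\rho_i$ with $\sigma_i\to\rho$.

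Put $\tau_i=\sigma_i$ if $h(\rho)=0$, and $\tau_i=(\sigma_i+\rho_i^+)/2$ otherwise. We claim that $\tau_i$ is a limit of processes in $\Er_{8k}$ with $\bar h\ge h(\rho)$. Only the second case needs a proof. Take independent samples $x$ from $\sigma_i$ and $x'$ from $\rho_i^+$, and an independent standard Gaussian i.i.d.\ field $w$. The joint system is isomorphic to an i.i.d.\ field, so it is ergodic. The events that the sum of $w$ over a F{\o}lner set is positive form an asymptotically invariant sequence $I_j$ with probabilities $1/2$. Set $y_g=x_g$ if $gw\in I_j$ and $y_g=x'_g$ otherwise. The distribution of $y$ tends to $\tau_i$ as $j\to\infty$, and for every finite $F$,
$$
 H(y|_F)\ge H\big(y|_F\,\big|\,w\big)\ge\tfrac12|F|\,\big(\bar h(\sigma_i)+\bar h(\rho_i^+)\big)\ge|F|\,h(\rho).
$$
This proves the claim.

By (\ref{eq:copy}) and (\ref{eq:rev}), $\tau_i\in\overline{\Gamma_l\rho}$ with $l=(32k)^2$. The $\tau_i$ are free and tend to $\rho$, so~(\ref{eq:cont}) gives $\Delta(\tau_i)\to0$. Hence $J(\rho_i)=J(\sigma_i)\to J(\rho)$, and (c) holds.

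{\em Step 3.}
We use Tanner's codes \cite{tan}, the expansion bound of \cite{ss}, and the overlap argument of Gamarnik and Sudan \cite{gs}. Related processes on free products of cyclic groups were studied by Austin, Bowen and Shriver \cite{abs}.

Let $T$ be a set of $d$ {\em directions}, with an involution $i\mapsto i^*$ that has no fixed points, and let $t_i\in G$ satisfy $t_{i^*}=t_i^{-1}$. Put $Qf=d^{-1}\sum_if\circ t_i$. Let $C$ be a finite set of words indexed by $T$, any two of which differ in at least $d/2$ places. Define
\begin{equation}\label{eq:code}
 X=\{x\in C^G:\ x_g(i)=x_{t_ig}(i^*)\text{ for all }g\in G,\ i\in T\}.
\end{equation}
Let $Y$ be a system. Assume that, on the product of $Y$ with any i.i.d.\ field, $Q$ has norm at most $\lambda<1/2$ on the functions of mean zero. We prove the following.

\smallskip
{\em Let $w$ be an i.i.d.\ field independent of $y\in Y$. If the codings given by functions $\eta_n(y,w)$ converge to a process supported on $X$, then there are functions $\eta_n^0(y)$ with $\Pr(\eta_n\ne\eta_n^0)\to0$.}
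\smallskip

Say that a field $x$ is {\em valid at $e$} if $x_e$ and all the $x_{t_i}$ belong to $C$, and $x_e(i)=x_{t_i}(i^*)$ for all $i$. The probability $\epsilon_n$ that $\bar\eta_n$ is not valid at $e$ tends to 0. Let $w'$ be an independent sample distributed as $w$, and let $U_g$ be independent and uniform on $[0,1]$. For $p\in[0,1]$ put $w^p_g=w'_g$ if $U_g<p$, and $w_g^p=w_g$ otherwise. Define
$$
 R=\{\eta_n(y,w)\ne\eta_n(y,w^p)\},\qquad a=a(p)=\Pr(R).
$$
Then $a(0)=0$. The function $a(p)$ is continuous, as one sees by approximating $\eta_n$ by functions of $y$ and finitely many coordinates of $w$.

Two fields that are valid at $e$ and differ at $e$ must differ at $t_i$ for at least half of the directions $i$. Therefore
$$
 \tfrac12(a-2\epsilon_n)\le\langle Q1_R,1_R\rangle\le a^2+\lambda a .
$$
With $\kappa=1/2-\lambda$ this reads $a(\kappa-a)\le\epsilon_n$. Once $\epsilon_n<\kappa^2/4$, the value $a=\kappa/2$ is excluded. By continuity $a(1)<\kappa/2$, and so $a(1)\le2\epsilon_n/\kappa$. Since $w^1=w'$, Fubini's theorem gives a fixed value of $w'$ for which $\eta_n^0(y)=\eta_n(y,w')$ is as required.

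{\em Step 4.}
Let $G$ be non-amenable. By Kesten's theorem \cite{kes}, $P$ has norm less than 1 on $\ell^2(G)$. Take $T=S^m\times\{1,-1\}$, let the involution change the sign, and put $t_{(s_1,\dots,s_m,\pm1)}=(s_1\cdots s_m)^{\pm1}$. Then $Q=P^m$. Choose $m$ so that $d\ge8$ and $\|Q\|\le1/4$ on $\ell^2(G)$. The same bound holds on the mean-zero functions of an i.i.d.\ field, since these form a subrepresentation of a multiple of the regular representation (see \cite{kec}).

Let $q\ge d$ be a prime. Let $C$ be the Reed--Solomon code, consisting of the values, at $d$ distinct points, of the polynomials of degree at most $d/2$ over $\Z/q\Z$. Distinct codewords differ in at least $d/2$ places, and any $d/2+1$ coordinates of a codeword can be prescribed arbitrarily. The set $X$ of~(\ref{eq:code}) is now a compact abelian group, on which $G$ acts by automorphisms.

We show that $X$ contains a non-constant field. Call the pairs $\{(g,i),(t_ig,i^*)\}$ {\em edges}. An element of $X$ is a labelling of the edges by $\Z/q\Z$ in which every site sees a codeword. Fix $i_0\in T$ and $g_0\ne e$. The edges containing $(e,i_0)$ and $(g_0,i_0)$ are distinct; prescribe the labels 0 and 1 on them. By compactness it suffices to find, for each finite $V\subset G$, a labelling with these two values in which all the sites of $V$ see codewords.

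We use induction on $|V|$. Since $\langle Q1_V,1_V\rangle\le|V|/4$, some $v\in V$ has at most $d/4$ directions $i$ with $t_iv\in V$. Take a labelling that works for $V\setminus\{v\}$. Keep the labels at $v$ in those directions and on the two prescribed edges. This fixes at most $d/4+2\le d/2$ coordinates. The other edges at $v$ are distinct and are not seen by any other site of $V$, so we can relabel them to complete a codeword at $v$. The induction is finished.

The constant fields thus form a proper closed subgroup of $X$, which has Haar measure at most $1/2$. So the Haar measure has an ergodic component $\omega$ under which $x_e$ is not almost surely constant. By Step 3, with $Y$ a single point, $\omega$ is not a limit of $B$-processes.

{\em Step 5.}
Let $\mathcal B$ be the class of limits of $B$-processes. Each $\mathcal B\cap\St_l$ is closed, since in the approximating processes the letters outside $[l]$ can be replaced by 0. The class $\mathcal B$ is preserved by sliding block codes, which act continuously, and hence by all codings. Append a fair bit to $\omega$. The resulting process $\rho$ is free and ergodic, and $\rho\notin\mathcal B$.

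There is a free ergodic $\rho'\in\mathcal B$ with $h(\rho')=h(\rho)$. If $h(\rho)>0$, take an i.i.d.\ process with $H(x_e)=h(\rho)$. By \cite{s2} its entropy is $\min\{H(x_e),h_{\sup}\}$, where $h_{\sup}$ is the supremum of the finite entropies of free ergodic systems, and this minimum equals $h(\rho)$. If $h(\rho)=0$, we use a result of Bowen \cite[Section 4]{bo3}: every non-amenable group has a system of zero entropy that is an inverse limit of factors of i.i.d.\ fields and has every i.i.d.\ field as a factor. This system is free and ergodic, all its codings belong to $\mathcal B$, and it has a copy $\rho'$ by the generator theorem.

Every limit of copies of $\rho'$ lies in $\mathcal B$, so $\rho$ is not one. By Theorem~\ref{th:main}, some strongly observable invariant $K_b$ separates $\rho$ from $\rho'$. Hence (b) fails, and the theorem is proved.

\medskip
{\em Proof of Theorem~\ref{th:ex}:}
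Step 1 constructs a process $\mu$ such that $\mu^{10}$ and $\mu\times\beta$ are codings of each other for every i.i.d.\ process $\beta$. Step 2 chooses $\beta$ to make their entropies equal. Step 3 separates them.

{\em Step 1.}
Let $T$ consist of the 16 free generators of $\F_8$ and their inverses taken together, with $t_i=i$ and $i^*=i^{-1}$. Let $C$ be the Reed--Solomon code with $d=16$ and $q=17$, so that $|C|=17^9$. Let $\mu$ be the Haar measure on the group $X$ of~(\ref{eq:code}). On different cosets of $\F_8$ it consists of independent samples of a Markov chain $\mu_0$ indexed by the tree $\F_8$. In this chain the codeword at the root is uniform, and each further codeword is uniform given the one symbol that it shares with its parent.

Any three coordinates of a uniform codeword are independent. Exploring the tree outwards, we see that for a fixed $i$ the symbols $x_g(i)$, $g\in G$, are i.i.d.\ and uniform. In particular, $\mu$ is free. Also, the restrictions of $\mu_0$ to two subtrees at distance at least 2 are independent, because they interact only through two different coordinates of a codeword between them. So $\mu_0$ is mixing.

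Realize an i.i.d.\ field with uniform values in the circle. Then $\F_8$ acts on its product with $X$ by automorphisms of a compact abelian group, and the action is mixing. Non-trivial characters therefore have finite, hence trivial, stabilizers in $\F_8$. The functions of mean zero thus form a multiple of the regular representation of $\F_8$, on which $\|Q\|=\sqrt{15}/8<1/2$ \cite{kes}. So the system $\mu$ can serve as $Y$ in Step 3 of the preceding proof. Mixing of $\mu_0$ also shows that $\mu^{10}$ and $\mu\times\beta$ are ergodic.

Let $a_1,a_2$ be the free generators of $\F_2$. The Ornstein--Weiss map \cite{ow87}
$$
 x\mapsto\big((x_{a_1g}-x_g)_{g\in G},\ (x_{a_2g}-x_g)_{g\in G}\big)
$$
is a continuous equivariant homomorphism from $X$ to $X\times X$, since $a_1$ and $a_2$ commute with $\F_8$. It is onto, because the Cayley graph of $\F_2$ is a tree. So it sends $\mu$ to $\mu\times\mu$. Iterating, we obtain infinitely many independent samples of $\mu$ from one, and each of them provides an i.i.d.\ field. Hence $\mu^{10}$ and $\mu\times\beta$ are codings of $\mu$. As $\mu$ is a coding of both, they are codings of each other.

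{\em Step 2.}
Bowen's $f$-invariant of processes on $\F_8$ is an isomorphism invariant that satisfies $f\le H(x_e)$ \cite{bo1}. For a Markov chain it equals $H(x_e)-\sum_sI(x_e;x_s)$, where $s$ runs over the 8 free generators and $I$ is mutual information \cite{bo2}. It is thus additive on products of Markov chains, and $f(\mu_0)=9\log17-8\log17=\log17$.

Let $\nu_0$ be a Markov chain on $\F_8$ with a non-constant letter, and let $\nu$ be the process on $G$ made of its independent samples on the cosets. We claim that $h(\nu)\ge f(\nu_0)$. By~(\ref{eq:rev}) it suffices to show $H(\phi(x)_e)\ge f(\nu_0)$ for every lossless sliding block code $\phi$. Choose a finite quotient $V$ of $\F_2$ that separates the $\F_2$-coordinates of the sites in the window of $\phi$. Then $\phi$ induces an injective code on the fields indexed by $\F_8\times V$. It turns the $\F_8$-process $\nu_0^{|V|}$ into a copy whose letter consists of $|V|$ entries, each distributed as $\phi(x)_e$. So $|V|f(\nu_0)\le|V|H(\phi(x)_e)$, as claimed.

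Let $\beta_t$ be an i.i.d.\ process with $H(x_e)=t>0$, and put $r(t)=h(\mu\times\beta_t)$. The claim and the obvious upper bound give
$$
 h(\mu^{10})\ge10\log17,\qquad t\le r(t)\le9\log17+t .
$$
On a group containing $\Z$, i.i.d.\ processes with equal $H(x_e)$ are isomorphic \cite{ste}. Thus $\beta_{t+t'}$ is isomorphic to $\beta_t\times\beta_{t'}$, and $r(t+t')\le r(t)+t'$. The number $t_*=\inf\{t:r(t)\ge h(\mu^{10})\}$ is positive and finite. Applying the last inequality on each side of $t_*$ gives $r(t_*)=h(\mu^{10})$. Put $\beta=\beta_{t_*}$.

{\em Step 3.}
The process $\mu^{10}$ is supported on a set of the form~(\ref{eq:code}), for the code $C^{10}$ with symbols in $(\Z/17\Z)^{10}$. Suppose that it is a limit of copies of $\mu\times\beta$, given by generators $\eta_n(x,w)$ with values in a fixed $[l]$. By Step 3 of the preceding proof there are functions $\eta_n^0(x)$ with $\Pr(\eta_n\ne\eta_n^0)\to0$. Let $\theta_n=0$ where $\eta_n=\eta_n^0$, and $\theta_n=1+\eta_n$ elsewhere. The pair $(x_e,\theta_n)$ is a generator of $\mu\times\beta$, and $H(\theta_n)\to0$. Hence $h(\mu\times\beta)\le9\log17$, contrary to Step 2. By Theorem~\ref{th:main}, some $K_b$ separates $\mu^{10}$ from $\mu\times\beta$, which proves the theorem.

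\end{document}
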